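\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\hit}{hit}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\Hod}{\mathcal{H}od}
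\newcommand{\bB}{\mathbb B}
\newcommand{\bV}{\mathbb V}
\newcommand{\bL}{\mathbb L}
\newcommand{\vac}{|0\rangle}
\newcommand{\SL}{\mathrm{SL}}

\title[Theta functions on the moduli space of irregular connections]
{Theta Functions on the Moduli Space of Irregular Connections and
Linearization of Generalized Isomonodromic Deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all sections of the theta line bundle on the moduli space of meromorphic connections with prescribed polar invariants. The structure group is any simply laced simple group, and the genus and the orders of the poles are arbitrary. The space of sections is the tensor product of the level one theta functions on the moduli stack of bundles with the coinvariants of irregular Whittaker modules over the $W$-algebra whose central charge is the rank. Consequently, when the moduli space is reduced, the conformal blocks produced by connections span a dense subspace of all irregular conformal blocks. For $\SL_r$-connections with a generic ramified pole we prove that these blocks determine the connection. Finally we show that along a generalized isomonodromic deformation the blocks satisfy a linear differential equation, which for generic poles is the same for all leaves.
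\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a smooth complex projective curve $C$ of genus $g$, with canonical bundle $K$, and a nonzero effective divisor $D=\sum m_xx$ such that $\ell:=\deg K(D)>0$. Let $G$ be a simple, simply connected group of type $A$, $D$ or $E$, for instance $\SL_r$. A connection $\nabla$ on a $G$-bundle $E$ with poles bounded by $D$ has the form $d+A(z)dz$ near $x$, where $z^{m_x}A(z)$ is holomorphic. Evaluating the invariant polynomials of $G$ on the polar parts, we get finitely many numbers, which we call the polar invariants. For $\SL_r$, general values of these numbers prescribe the exponents of logarithmic or generic unramified poles. Special values give the generic ramified poles of \cite{I}, and still more special values give degenerate irregular singularities. We write $\cM(a)$ for the moduli stack of semistable connections with polar invariants $a$.

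Moduli spaces of connections are the phase spaces of the generalized isomonodromic deformation of Jimbo, Miwa and Ueno \cite{JMU}. Their algebraic theory was developed in \cite{IIS,IS} for logarithmic and unramified poles. Ramified poles were treated by Bremer and Sage \cite{BrS} over $\mathbb P^1$ and by Inaba \cite{I} in any genus, and the corresponding $\lambda$-connections were recently studied by Inaba and Komyo \cite{IK}. In \cite{I} the deformation is obtained as an algebraic foliation. Its most important invariant, the tau function, is not a function on the phase space. It comes from a section of the theta line bundle $\Theta$, the ample generator of the Picard group of $\Bun_G$. On $\Bun_G$ itself, the space
\[
 H:=H^0(\Bun_G,\Theta)
\]
is a space of conformal blocks of the affine Lie algebra, by the theorem of Beauville--Laszlo, Faltings and Kumar--Narasimhan--Ramanathan \cite{BL,Fa1,KNR}. Our first aim is the counterpart of this theorem on $\cM(a)$.

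The relation between isomonodromy and field theory goes back to Sato, Miwa and Jimbo \cite{SMJ}, and to Moore \cite{Mo} for irregular poles. Gamayun, Iorgov and Lisovyy \cite{GIL} found that the Painlev\'e VI tau function is a Fourier series of Virasoro conformal blocks with $c=1$, and Iorgov, Lisovyy and Teschner \cite{ILT} explained this formula. Versions for $W$-algebras are in \cite{Ga,GM,BE}, and irregular Virasoro versions are in \cite{Na,NN}. Hao and Neitzke \cite{HN} regard the blocks in question as eigenvectors of the Verlinde loop operators on a general curve. All these works attach particular conformal blocks to connections or to monodromy data. They lead to the question of whether the two theories are equivalent. Does every theta function on $\cM(a)$ come from conformal field theory, and do connections account for all conformal blocks? We have not found an answer in the literature. We show that both hold.

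Let $\cW$ be the principal $W$-algebra of $G$ with central charge $\operatorname{rank}G$. In Section~\ref{s:local} we attach to the polar invariants at $x$ a Whittaker module $V_x(a)$ over $\cW$, which is a Verma module if $m_x=1$. Let $\cC(a)$ be the space of coinvariants of $\bigotimes_xV_x(a)$ on $C$. Its dual is the space of irregular conformal blocks. In Section~\ref{s:map} we construct theta functions from coinvariants. Our main result is the following (see Theorem~\ref{t:main} and Corollary~\ref{c:dense}).

\begin{Theorem}\label{t:1}
For every $a$, the natural map
\[
 \Phi_a\colon H\otimes\cC(a)\longrightarrow H^0(\cM(a),\Theta)
\]
is an isomorphism. If $\cM(a)$ is reduced, then the blocks attached to connections span a dense subspace of the space of all irregular conformal blocks.
\end{Theorem}

The factor $H$ is one dimensional if $g=0$ or $G=E_8$. For the proof we rescale the connections, as in Simpson's Hodge filtration \cite{Si}, and we rescale the polar invariants together with them. The limit is independent of $a$. It consists of the Higgs bundles whose polar invariants vanish. At a multiple pole all of these have singular spectral curves, so the limit cannot be treated through a smooth Hitchin fiber of its own. We compute its theta functions in Section~\ref{s:higgs} by base change from the full meromorphic Hitchin system, using the vanishing theorem of Halpern-Leistner and Teleman \cite{HL}.

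At a generic ramified pole, the Whittaker module maps onto the whole basic representation of the affine Lie algebra. In Section~\ref{s:ram} we deduce that no information is lost in passing to blocks (see Theorem~\ref{t:emb}).

\begin{Theorem}\label{t:2}
Let $G=\SL_r$, and assume that one of the poles is generic ramified. Then the sections in Theorem~\ref{t:1} have no common zero, and they separate the points and the tangent vectors of $\cM(a)$.
\end{Theorem}

If this is the only pole, the image is a linear section of an orbit of the loop group. This is a higher genus form of the description of string equations in \cite{KS,FKN}. In Section~\ref{s:iso} we let the curve and the polar invariants move (see Theorem~\ref{t:lin}).

\begin{Theorem}\label{t:3}
Along a generalized isomonodromic deformation with regular leading terms, the suitably normalized conformal block of the connection satisfies an explicit linear differential equation. If all poles are generic, the coefficients of this equation depend only on the motion of the curve and of the polar invariants.
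\end{Theorem}

Thus the nonlinear system of \cite{I}, with trivial determinant and generic poles, one of them ramified, embeds in a linear system and spans it. For the first Painlev\'e equation, Theorem~\ref{t:1} says that $\tau,\tau',\tau'',\dots$ is a basis of the theta functions on the space of initial conditions.

Several ingredients are borrowed. Twisting a level one module by a connection underlies \cite{SMJ,Mo,BM,GM}. Relations between $W$-algebras and moduli of connections appear in \cite{BZN} and, as a limit of the coset construction, in \cite{FG}. The role of the Virasoro algebra in isomonodromy is explained in \cite{BZF}, and the description of irregular times by modes is due to Gaiotto and Teschner \cite{GT}. Our statements are algebraic, and we make no claim about the convergence of Fourier series of blocks.

\section{Moduli stack of connections with fixed polar invariants}\label{s:moduli}

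Let $\fg$ be the Lie algebra of $G$, and let $(\,,)$ be the invariant form for which roots have square length $2$. We write $l$ for the rank, $h$ for the Coxeter number and $Z$ for the center of $G$. Choose homogeneous generators $p_1,\dots,p_l$ of $\C[\fg]^G$, of degrees $d_1,\dots,d_l$, with $p_1(X)=(X,X)/2$. For $\SL_r$ we take $p_i(X)=\operatorname{tr}X^{i+1}/(i+1)$. The gradient of $p_i$ is denoted by $p_i^\sharp\colon\fg\to\fg$. We put $C^\circ=C\setminus D$ and fix a local coordinate $z$ at each point of $D$.

An $\hbar$-connection with poles bounded by $D$ is locally $\hbar d+A\,dz$ with $z^{m_x}A$ holomorphic. A change of trivialization $\sigma$ replaces $A$ by $\Ad(\sigma)A-\hbar\sigma'\sigma^{-1}$; for $\hbar=1$ we denote this by $A^\sigma$. The last term is holomorphic, so the polar part is a section of $\ad E\otimes K(D)|_D$.

\begin{Definition}
The \emph{polar invariants} of an $\hbar$-connection are the values of the $p_i$ on its polar part. They form a point of
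\[
 \fc_D:=\bigoplus_iH^0\big(D,K(D)^{d_i}|_D\big).
\]
\end{Definition}

Put
\[
 \bB=\bigoplus_iH^0\big(C,K(D)^{d_i}\big),\qquad
 \bB_0=\bigoplus_iH^0\big(C,K^{d_i}((d_i-1)D)\big).
\]
Since $\ell>0$, the restriction $\bB\to\fc_D$ is surjective with kernel $\bB_0$. If $n_+$ is the number of positive roots, the Riemann--Roch theorem gives
\begin{equation}\label{e:dim}
 N:=\dim\bB_0=l(g-1)+n_+\ell,\qquad N+\dim\bB=\ell\dim G.
\end{equation}
Semistability is defined by Ramanathan's inequalities for the parabolic reductions preserved by the $\hbar$-connection. We use the following results.

\begin{Theorem}[\cite{FHZ}; see also \cite{AHLH} for (3)]\label{t:FHZ}\leavevmode
\begin{enumerate}
\item The semistable triples $(\hbar,E,\nabla)$ form an open substack $\Hod$ of finite type. It is smooth over the $\hbar$-line and stable under rescaling of $(\hbar,\nabla)$.
\item Suppose that a family over a discrete valuation ring has a semistable generic fiber. After an extension of the ring, this generic fiber extends to a family in $\Hod$.
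\item The fiber $\cH$ of $\Hod$ over $\hbar=0$ has a good moduli space, which is proper over $\bB$ through the Hitchin map $\hit(E,\varphi)=(p_i(\varphi))_i$.
\end{enumerate}
\end{Theorem}

Let $\cM$ be the fiber of $\Hod$ over $\hbar=1$. For $a\in\fc_D$, let $\cM(a)$ be the scheme theoretic fiber of $\cM\to\fc_D$.

\begin{Example}\label{x:ram}
Let $G=\SL_r$, $m=m_x\geq2$ and $w^r=z$. Let $J$ be the matrix of multiplication by $w$ in the basis $1,w,\dots,w^{r-1}$ of $\C[[w]]$ over $\C[[z]]$. The generic ramified formal connections of \cite{I} with trivial determinant are
\[
 A_\nu\,dz=\sum_{k=1}^{r-1}\nu_k(z)J^k+
 \operatorname{diag}\Big(\frac{2k+1-r}{2r}\Big)_{0\le k<r}\frac{dz}z,
 \qquad \nu_k\in\sum_{j=0}^{m-2}\C z^{j-m}dz,
\]
where the leading coefficient of $\nu_1$ is not zero. The characteristic polynomial of $z^mA_\nu$ is an Eisenstein polynomial.
\end{Example}

\begin{Definition}
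We say that $a$ is \emph{generic ramified} at $x$ if $G=\SL_r$ and $a$ agrees at $x$ with the polar invariants of some $A_\nu$. We say that $a$ is \emph{generic} at $x$ if it is generic ramified, or if it forces the leading coefficient of the connection to be regular semisimple.
\end{Definition}

\begin{Lemma}\label{l:generic}\leavevmode
\begin{enumerate}
\item Assume that $a$ is generic ramified at $x$. Then every point of $\cM(a)$ over $\C$ or $\C[\epsilon]/(\epsilon^2)$ has a formal trivialization at $x$ in which the connection matrix is $A_\nu$.
\item If $a$ is generic at all poles, then $\cM(a)$ is smooth at every irreducible connection. In particular it is smooth if one of the poles is ramified.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The matrix $z^mA$ is nilpotent at $z=0$, and its determinant has a simple zero there. So it has a cyclic vector, and modulo $z^m$ it is conjugate to $z^mA_\nu$. A generic $\nu$-ramified structure in the sense of \cite{I} depends only on the restriction to $mx$. Hence \cite[Corollary~4.3]{I} gives a formal gauge transformation to $A_\nu$. Its determinant is horizontal, hence constant, and can be normalized to $1$.

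(2) The obstruction to realizing a given deformation of the polar part lies in $\mathbb H^2$ of the complex $\ad E(-D)\to\ad E\otimes K$. This space is dual to the space of horizontal sections of $\ad E$, which vanishes. Moreover, the map $(p_i)_i$ is smooth at regular elements of $\fg$. So $\cM\to\fc_D$ is smooth at the given point. The last assertion holds because $d+A_\nu dz$ is irreducible.
\end{proof}

\section{Whittaker module attached to a polar part}\label{s:local}

Let $L=\bigoplus_{j\ge0}L_j$ be the integrable vacuum module of level one of the affine Lie algebra of $\fg$. It is a vertex algebra with $L_0=\C\vac$, $L_1=\fg$, and a conformal vector $\omega$ of central charge $l$. We write $Y(u,z)=\sum u_{(n)}z^{-n-1}$, and we write $\hat y$ for the action of $y\in\fg((z))$. The group $G((z))$ acts projectively on $L$, and $\hat\sigma$ denotes a lift of $\sigma$. The subgroup of positive loops acts linearly. We put $\cW=L^G$.

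\begin{Theorem}[\cite{Fr,BS,FF}; see also \cite{FKRW,ACL}]\label{t:W}
The vertex algebra $\cW$ is the principal $W$-algebra of central charge $l$, embedded in the Heisenberg subalgebra of $L$ by the Miura map. It is strongly generated by elements $W_1=\omega,W_2,\dots,W_l$ of weights $d_i$. These can be chosen so that $(-1)^{d_i}W_i$ is the polynomial $p_i$ in the Heisenberg currents, plus terms containing derivatives.
\end{Theorem}

The last property means that
\begin{equation}\label{e:symbol}
 \text{the $L_0$-component of }\exp(-X_{(1)})W_i\text{ is }p_i(X)\vac
\end{equation}
for $X$ in the Cartan subalgebra. By $G$-invariance this holds for all $X\in\fg$.

We extend $Y(\cdot,z)$ linearly over Laurent series in $z$, and let $Xt^n\in\fg[[t]]$ act on $L$ by $X_{(n)}$. The commutator formula gives
\begin{equation}\label{e:comm}
 [\hat y,Y(u,z)]=Y\big(y(z+t)u,z\big),\qquad
 \hat\sigma Y(u,z)\hat\sigma^{-1}=Y\big(\sigma(z+t)u,z\big).
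\end{equation}
The second identity follows from the first, because root subgroups generate $G((z))$. For positive loops it holds over any coefficient ring, since they form a reduced group scheme.

\begin{Definition}
Let $R$ be a commutative $\C$-algebra and $A\in\fg\otimes R((z))$. Let $\gamma_A\in G\big(R((z))[[t]]\big)$ be the solution of $\partial_t\gamma_A=-A(z+t)\gamma_A$ which equals $1$ at $t=0$. For $W\in\cW$ we define a field on $R\otimes L$ by
\[
 W^A(z):=Y(\gamma_AW,z).
\]
\end{Definition}

\begin{Lemma}\label{l:twist}
The fields $W^A(z)$ make $R\otimes L$ a $\cW$-module. For $R=\C$, $\sigma\in G((z))$ and $y\in\fg((z))$, we have
\begin{equation}\label{e:cov}
 \hat\sigma W^A(z)\hat\sigma^{-1}=W^{A^\sigma}(z),\qquad
 [\hat y,W^A(z)]=-\frac d{d\epsilon}\Big|_{\epsilon=0}W^{A+\epsilon(y'+[A,y])}(z).
\end{equation}
\end{Lemma}

\begin{proof}
The differential ring $S=R((z))$ is a commutative vertex algebra. The vertex algebra $S\otimes L$ acts on $R\otimes L$ by $f\otimes u\mapsto f(z)Y(u,z)$. So it suffices to show that $W\mapsto\gamma_AW$ is a homomorphism $\cW\to S\otimes L$.

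Extend the derivation to $S'=S\otimes\C[G]$ in such a way that the tautological point $\sigma\in G(S')$ satisfies $\partial\sigma=-A\sigma$. By \eqref{e:comm} for positive loops, $e^{t\partial}\sigma\in G(S'[[t]])$ acts on $S'\otimes L$ as an automorphism of vertex algebras. We have $e^{t\partial}\sigma=\gamma_A\sigma$, and $\sigma$ fixes $\cW$. This proves the first assertion.

The formulas \eqref{e:cov} follow from \eqref{e:comm}, from the equality $\gamma_{A^\sigma}=\sigma(z+t)\gamma_A\sigma(z)^{-1}$, and from the $G$-invariance of $W$.
\end{proof}

\begin{Example}
For $f\in\C((z))$, put $T(f)=\res f(z)Y(\omega,z)dz$, and define $T^A(f)$ in the same way from $\omega^A(z)$. Since $X_{(1)}\omega=X$ and $X_{(2)}\omega=0$, we get
\begin{equation}\label{e:vir}
 T^A(f)=T(f)-\widehat{fA}+\tfrac12\res f\,(A,A)\,dz .
\end{equation}
\end{Example}

Give the derivative $\partial^kA$ the weight $k+1$. If $A$ has a pole of order at most $m\ge1$, then a differential monomial in $A$ of weight $e$ has a pole of order at most $me$. If the monomial contains a derivative, the order is at most $m(e-1)+1$.

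\begin{Lemma}\label{l:expand}
The $L_j$-component of $\gamma_AW_i$ is a differential polynomial in $A$ of weight $d_i-j$. Modulo monomials containing derivatives, the $L_0$-component $c_i(A)\vac$ equals $p_i(A)\vac$, and the $L_1$-component equals $-p_i^\sharp(A)$.
\end{Lemma}

\begin{proof}
The operator $\gamma_A$ is a series in the operators $(\partial^kA)_{(k+1)}$, which lower the weight by $k+1$. Its part without derivatives is $\exp(-A_{(1)})$. In view of \eqref{e:symbol}, only the $L_1$-component $\eta(X)$ of $\exp(-X_{(1)})W_i$ remains to be found. The map $\eta$ is $G$-equivariant, so $\eta(X)$ commutes with $X$. Let $X$ be regular semisimple. Differentiating \eqref{e:symbol} in a direction $X_1$ which commutes with $X$, we get $-(X_1,\eta(X))=(X_1,p_i^\sharp(X))$. Hence $\eta=-p_i^\sharp$.
\end{proof}

Let $R_m$ be the ring of polynomial functions on $z^{-m}\fg[[z]]$. We apply Lemma~\ref{l:twist} to the universal $A$. Then $R_m\otimes L$, the space of polynomial maps $A\mapsto u(A)\in L$, becomes a $\cW$-module. Let $\bV_m$ be the submodule generated by the constant map $v=\vac$. Write $W_{i,n}$ for the action of $(W_i)_{(n)}$. Let $F_p\bV_m$ be the span of the vectors $W_{i_1,n_1}\cdots W_{i_k,n_k}v$ with $\sum d_{i_j}\le p$.

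\begin{Proposition}\label{p:local}\leavevmode
\begin{enumerate}
\item Every $u\in\bV_m$ satisfies $u(A^\sigma)=\sigma u(A)$ for $\sigma\in G[[z]]$.
\item We have $W_{i,n}v=0$ for $n\ge md_i$, and $W_{i,n}v=\chi_{i,n}v$ for $m(d_i-1)\le n<md_i$. Here the functions $\chi_{i,n}\in R_m$ generate the algebra of polar invariants.
\item The map $W_{i_1,n_1}\cdots W_{i_k,n_k}v$ has degree $\sum d_{i_j}$ in $A$. Its top degree part is $\prod_j\res z^{n_j}p_{i_j}(A)dz\cdot\vac$, provided that all $n_j<md_{i_j}$.
\item A mode of an element of $\cW$ of weight $d$ maps $F_p$ to $F_{p+d}$, and the $W_{i,n}$ commute on $\operatorname{gr}\bV_m$. The ordered monomials in the $W_{i,n}$ with $n<md_i$, applied to $v$, form a basis of $\bV_m$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Assertion (1) follows from \eqref{e:cov}, and (3) follows from Lemma~\ref{l:expand}.

The series $Y(u,z)\vac$ has no pole. So Lemma~\ref{l:expand} gives
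\[
 W_i^A(z)\vac=c_i(A)\vac+O\big(z^{-m(d_i-1)}\big).
\]
This proves the formulas in (2), with $\chi_{i,n}=\res z^nc_i(A)dz$. Adding a holomorphic term to $A$ changes $c_i(A)$ by $O(z^{-m(d_i-1)})$, so $\chi_{i,n}$ depends only on the polar part. By (1) it is invariant under conjugation. By the theorem of Ra\"is and Tauvel \cite{RT}, the invariant polynomials on polar parts are generated by the functions $\res z^np_i(A)dz$ with $m(d_i-1)\le n<md_i$. These are the top degree parts of the $\chi_{i,n}$. Hence the $\chi_{i,n}$ are generators too.

By strong generation, a mode of an element of weight $d$ is a locally finite sum of products of the $W_{i,n}$ of total weight at most $d$. The commutator $[W_{i,n},W_{j,k}]$ is a sum of modes of elements of weight less than $d_i+d_j$. This proves the first sentence of (4). Together with (2), it shows that the monomials span. They are independent by (3), because the Kostant slice shows that the functions $\res z^np_i(A)dz$ with $n<md_i$ are algebraically independent.
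\end{proof}

By (2), multiplication by polar invariants preserves $\bV_m$, and it commutes with $\cW$.

\begin{Definition}
The \emph{Whittaker module} $V_x(a)$ is the quotient of $\bV_{m_x}$ obtained by specializing the polar invariants at $x$ to their values in $a$.
\end{Definition}

\begin{Remark}
The spanning argument applies to any module generated by a vector as in (2). So $V_x(a)$ is the universal module with these eigenvalues. For $\SL_2$, the algebra $\cW$ is the Virasoro algebra with $c=1$. In that case the Virasoro modes of indices $m-1,\dots,2m-2$ act on $v$ by scalars and the higher ones kill $v$, as in \cite{GT}. A ramified pole corresponds to an irregular vector of half-integer rank.
\end{Remark}

\section{Construction of theta functions from coinvariants}\label{s:map}

Let $\cW_C\subset L_C$ be the vertex algebra bundles on $C$ \cite[Chapter~6]{FBZ}. A section $s\in H^0(C^\circ,\cW_C\otimes K)$ has an expansion $\sum_jf_j(z)u_j\,dz$ at each $x\in D$. It acts on a tensor product of $\cW$-modules indexed by $x\in D$, through the sum over $x$ of the operators $\sum_j\res f_j(z)Y(u_j,z)dz$. We put
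\[
 \bV=\bigotimes_x\bV_{m_x},\qquad V(a)=\bigotimes_xV_x(a),\qquad
 \cC(a)=V(a)\big/H^0(C^\circ,\cW_C\otimes K)\cdot V(a).
\]
The tensor product of the generators is again denoted by $v$.

Consider a mode $W_{i,n}$ at $x$ with $n<m_x(d_i-1)$. To it we attach the linear function $(\beta_j)_j\mapsto\res_xz^n\beta_i(z)dz$ on $\bB_0$, where $\beta_i=\beta_i(z)dz^{d_i}$. These functions span $\bB_0^*$. Choose modes $X_1,\dots,X_N$ whose functions $\xi_1,\dots,\xi_N$ form a basis of $\bB_0^*$.

\begin{Lemma}\label{l:span}
The vectors $X^\alpha v=X_1^{\alpha_1}\cdots X_N^{\alpha_N}v$ span $\cC(a)$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{p:local}, $\operatorname{gr}V(a)$ is a cyclic module over the polynomial ring in the modes $W_{i,n}$ at the points $x$, with $n<m_x(d_i-1)$. The remaining modes act on it by zero. Sending $W_{i,n}$ to $z^n\partial_z^{\otimes(d_i-1)}$, we identify the span of the variables with the space of principal parts along $D$ of the bundle $\bigoplus_iK(D)^{1-d_i}$.

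The bundle $\cW_C$ is filtered by weight, with graded pieces $\cW_d\otimes K^{-d}$. Since $C^\circ$ is affine, for every $f\in H^0(C^\circ,K^{1-d_i})$ there is a section $s$ equal to $fW_i$ plus terms of lower weight. It acts on $\operatorname{gr}V(a)$ as the principal part of $f$. Therefore $\operatorname{gr}\cC(a)$ is a cyclic module over the symmetric algebra of $\bigoplus_iH^1(C,K(D)^{1-d_i})$. By Serre duality this last space is $\bB_0^*$.
\end{proof}

Put $\bL=\bigotimes_xL$ and $LG=\prod_xG((z))$. An element $\sigma\in LG$ defines a $G$-bundle $E_\sigma$, with an outer trivialization on $C^\circ$ and inner trivializations on the formal disks. Our convention is $s_{\rm out}=\sigma s_{\rm in}$ for the components of a section. We recall the following facts \cite{BL,Fa1,KNR,LS,Fa2}. The stack $\Bun_G$ is the double quotient of $LG$ by $G(C^\circ)$ and the positive loops. The fiber of $\Theta$ at $E_\sigma$ is dual to the line $\C\hat\sigma\vac\subset\bL$. The space $H$ is the space of $\fg(C^\circ)$-invariant functionals on $\bL$, and
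\begin{equation}\label{e:verlinde}
 \dim H=|Z|^g .
\end{equation}

Let $(E_\sigma,\nabla)\in\cM$, and let $A=(A_x)$ be the connection matrices in the inner trivializations. For $\theta\in H$ and $u\in\bV$, we define $\Phi(\theta\otimes u)(E_\sigma,\nabla)\in\Theta_{E_\sigma}$ to be the functional
\begin{equation}\label{e:Phi}
 \hat\sigma\vac\longmapsto\theta\big(\hat\sigma\,u(A)\big).
\end{equation}
It does not depend on the lift $\hat\sigma$. It does not depend on the outer trivialization, by the invariance of $\theta$, nor on the inner ones, by Proposition~\ref{p:local}\,(1). The formula makes sense in families. So we obtain a map
\[
 \Phi\colon H\otimes\bV\longrightarrow H^0(\cM,\Theta),
\]
which is linear over the ring of polar invariants.

\begin{Proposition}\label{p:ward}
We have $\Phi(\theta\otimes s\cdot u)=0$ for every $s\in H^0(C^\circ,\cW_C\otimes K)$. Hence $\Phi$ induces a map $\Phi_a\colon H\otimes\cC(a)\to H^0(\cM(a),\Theta)$.
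\end{Proposition}

\begin{proof}
As $\cM$ is smooth, we may check the identity at a closed point. In the outer trivialization, $\nabla$ is given by a $\fg$-valued form on $C^\circ$ whose expansions at the poles are $A^\sigma dz$. For $y\in C^\circ$, let $\gamma_y\in G(\widehat\cO_y)$ be the horizontal frame with value $1$ at $y$. It acts on the fiber of $L_C$ at $y$, independently of any coordinate. These operators define an $\cO$-linear map $\iota\colon\cW_C\to L_C$ over $C^\circ$. Near a pole, $\iota$ is the map $W\mapsto\gamma_{A^\sigma}W$. So \eqref{e:cov} gives
\[
 \hat\sigma\,(s\cdot u)(A)=\iota(s)\cdot\hat\sigma u(A),
\]
where $\iota(s)\in H^0(C^\circ,L_C\otimes K)$ acts on the untwisted module $\bL$. Since $L$ is generated by the currents, a $\fg(C^\circ)$-invariant functional is invariant under all of $H^0(C^\circ,L_C\otimes K)$ \cite[Sections~9.3 and~10.1]{FBZ}. Thus $\theta$ kills the right-hand side.
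\end{proof}

Given $\theta\in H$, a point $(E,\nabla)\in\cM(a)$ and a basis of the line $\Theta_E$, we get a functional $u\mapsto\Phi_a(\theta\otimes u)(E,\nabla)$ on $\cC(a)$. We call it the \emph{conformal block of $(E,\nabla)$} with respect to $\theta$.

\section{Theta functions on the moduli stack of Higgs bundles}\label{s:higgs}

Let $\cH_0=\hit^{-1}(\bB_0)\subset\cH$ be the scheme theoretic inverse image. The purpose of this section is the following statement.

\begin{Proposition}\label{p:higgs}
The multiplication map $H\otimes\C[\bB_0]\to H^0(\cH_0,\Theta)$ is an isomorphism.
\end{Proposition}

We need two lemmas. The first one adapts Ginzburg's argument \cite{Gi} to a non-reduced divisor.

\begin{Lemma}\label{l:flat}
The morphism $\hit\colon\cH\to\bB$ is flat.
\end{Lemma}

\begin{proof}
The stack $\cH$ is smooth, and each of its components has at least the expected dimension $\ell\dim G$. By \eqref{e:dim} it suffices to show that the fibers have dimension at most $N$. We prove this on the stack of all Higgs bundles. There, rescaling the Higgs field to zero and semicontinuity reduce us to the fiber over $0$.

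Let $\mathsf B\subset G$ be a Borel subgroup, and let $\mathfrak n$ be the Lie algebra of its unipotent radical. Let $\mathcal Y$ be the stack of $G$-bundles with a reduction to $\mathsf B$ over the scheme $D$. It is smooth of dimension $(g-1)\dim G+n_+\deg D=N$. A cotangent vector to $\mathcal Y$ is a section $\varphi$ of $\ad E\otimes K(D)$ whose restriction to $D$ lies in $\mathfrak n$.

Suppose that $\hit(E,\varphi)=0$. Then $\varphi$ is nilpotent, and there is a $\mathsf B$-reduction of $E$ over the function field for which $\varphi$ lies in $\mathfrak n$. The reduction extends to $C$. With it, $\varphi$ becomes a cotangent vector to $\mathcal Y$ whose pullback to $\Bun_{\mathsf B}$ is zero. Such covectors form a countable union of constructible sets on which the Liouville form vanishes. These sets are isotropic, so their dimension is at most $N$, as one sees in a smooth chart of $\mathcal Y$. The forgetful map from $T^*\mathcal Y$ to the stack of Higgs bundles is representable. Hence the fiber over $0$ has dimension at most $N$.
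\end{proof}

\begin{Lemma}\label{l:prym}
For general $\beta\in\bB$, we have $|\chi(\hit^{-1}(\beta),\Theta)|\le|Z|^g$.
\end{Lemma}

\begin{proof}
Let $\mathsf T$ be a maximal torus and $\mathsf W$ the Weyl group. Let $\Lambda\subset\Lambda^*$ be the root lattice and the weight lattice, so that $\Lambda$ is also the cocharacter lattice of $\mathsf T$. The bundles $K(D)^{d_i}$ are globally generated. So a general $\beta$ is transversal to the discriminant, and the cameral cover $\pi\colon\widetilde C\to C$ is smooth, with reflections as local monodromies. It is connected, because $\pi_*\cO$ is the sum of $\cO$ and negative powers of $K(D)$.

We use the standard description of such a fiber \cite{DG}, \cite[Section~4]{Ngo}, \cite[Section~3]{DP}. It is a torsor under the stack of torsors for $\mathcal J=(\pi_*\mathsf T)^{\mathsf W}$, and it is a $Z$-gerbe over an abelian variety $P$. The bundle $\pi^*E$ has a canonical $\mathsf B$-reduction. Twisting by a $\mathcal J$-torsor multiplies the associated $\mathsf T$-bundle by the induced $\mathsf W$-equivariant $\mathsf T$-bundle. Since $H\ne0$, the center acts trivially on $\Theta$, and $\Theta$ descends to $P$.

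For $\SL_2$, the variety $P$ is the Prym variety of a ramified double cover of $C$, and $\chi(P,\Theta)=2^g$ \cite{BNR}. Assume from now on that $l\geq2$. Then for each root $\alpha$ there is a root $\alpha'$ with $(\alpha,\alpha')=1$. Put $\mathcal Q=(\pi_*\Lambda)^{\mathsf W}$ and $\mathcal Q^*=(\pi_*\Lambda^*)^{\mathsf W}$. The existence of $\alpha'$ has three consequences.
\begin{itemize}
\item The root $\alpha$ is primitive in $\Lambda^*$, so $\mathcal J$ has connected fibers. The exponential sequence then identifies $H_1(P,\Z)$ with $H^1(C,\mathcal Q)$ modulo torsion.
\item The local coinvariants $\Lambda^*/\Z\alpha$ are torsion free, so $\mathcal Q^*[2]$ is the Verdier dual of $\mathcal Q$. Thus $H^1(C,\mathcal Q)$ and $H^1(C,\mathcal Q^*)$ are dual lattices modulo torsion.
\item Every class in $\Lambda^*/\Lambda$ has a representative orthogonal to $\alpha$. So $\mathcal Q^*/\mathcal Q$ is the constant sheaf $\Lambda^*/\Lambda$, of order $|Z|$.
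\end{itemize}
By the last two points, the determinant of the cup product form on $H^1(C,\mathcal Q)$ modulo torsion is at most $|H^1(C,\Lambda^*/\Lambda)|=|Z|^{2g}$. Since $\chi(P,\Theta)$ is the Pfaffian of $c_1(\Theta)$, it remains to identify $c_1(\Theta)$ with this form.

Let $c\in H^2(\widetilde C\times P,\Lambda\otimes\mathbb Q)$ be the Chern class of the universal $\mathsf T$-bundle. Then $\operatorname{ch}_2(\pi^*\ad E)=\frac12\sum_\alpha\alpha(c)^2=h\,(c,c)$. We have $\det R\Gamma(C,\ad E)=\Theta^{-2h}$, so the Grothendieck--Riemann--Roch theorem gives
\[
 c_1(\Theta)=-\frac1{2|\mathsf W|}\int_{\widetilde C}(c,c).
\]
The K\"unneth component of $c$ in $H^2(P)\otimes\Lambda$ is $\mathsf W$-invariant, hence zero. So only the component of type $(1,1)$ contributes, and this component is the map $\pi^*\colon H^1(C,\mathcal Q)\to H^1(\widetilde C,\Lambda)$. Therefore $c_1(\Theta)$ is the pullback of the cup product form on $H^1(\widetilde C,\Lambda)$, divided by $|\mathsf W|=\deg\pi$. This is the cup product form on $H^1(C,\mathcal Q)$.
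\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:higgs}]
The main theorem of \cite{HL} applies to semistable Higgs bundles with values in a line bundle of degree greater than $\max(0,2g-2)$. It states that a line bundle of positive level has no higher cohomology on their moduli stack. Thus $H^i(\cH,\Theta)=0$ for $i>0$. By Theorem~\ref{t:FHZ}\,(3), the complex $R\hit_*\Theta$ is therefore a coherent sheaf $\mathcal E$ on $\bB$.

Let $\bB'\subset\bB$ be an affine subspace. By Lemma~\ref{l:flat} and the Koszul resolution,
\[
 R\Gamma\big(\hit^{-1}(\bB'),\Theta\big)=R\Gamma\big(\bB,\mathcal E\otimes^L\cO_{\bB'}\big).
\]
The left-hand side has no cohomology in negative degrees. Taking points for $\bB'$, we see that $\mathcal E$ is locally free. Its fiber at $\beta$ is $H^0(\hit^{-1}(\beta),\Theta)$, and the higher cohomology of the fibers vanishes. By Lemma~\ref{l:prym} and \eqref{e:verlinde}, the rank of $\mathcal E$ is at most $\dim H$.

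Consider the natural map $H\otimes\cO_\bB\to\mathcal E$. It is injective on the fiber at $0$, because $\hit^{-1}(0)$ contains the dense open substack of semistable bundles in $\Bun_G$. So it is an isomorphism near $0$. Being equivariant under rescaling, it is an isomorphism everywhere. We conclude by taking $\bB'=\bB_0$.
\end{proof}

\section{Theta functions on the moduli stack of connections}\label{s:main}

\begin{Theorem}\label{t:main}
For every $a\in\fc_D$, the map $\Phi_a\colon H\otimes\cC(a)\to H^0(\cM(a),\Theta)$ is an isomorphism. The vectors $X^\alpha v$ with $\alpha\in\Z_{\ge0}^N$ form a basis of $\cC(a)$.
\end{Theorem}

Write $a=(a_i)_i$. Let $\cX\subset\Hod$ be the closed substack on which the polar invariants equal $(\hbar^{d_i}a_i)_i$. It is stable under rescaling. Its fiber over $\hbar=0$ is $\cH_0$, and division by $\hbar$ identifies the complement of this fiber with $\cM(a)\times\mathbb G_m$.

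The map $\cH\to\fc_D$ is flat by Lemma~\ref{l:flat}, and $\Hod$ is flat over $\mathbb A^1$. By the fiberwise criterion, $\Hod\to\mathbb A^1\times\fc_D$ is flat along $\hbar=0$. Hence $\cX$ is flat over $\mathbb A^1$.

We regard $s\in H^0(\cM(a),\Theta)$ as a section on $\cM(a)\times\mathbb G_m$. Let $F_p$ be the space of those $s$ for which $\hbar^ps$ extends to $\cX$. By flatness the extension is unique, and its restriction to $\cH_0$ defines an injection
\begin{equation}\label{e:gr}
 F_p/F_{p-1}\hookrightarrow H^0(\cH_0,\Theta)_p .
\end{equation}
The subscript $p$ denotes the part of degree $p$ in the Higgs field.

\begin{Lemma}\label{l:filt}
We have $\bigcup_pF_p=H^0(\cM(a),\Theta)$ and $F_{-1}=0$.
\end{Lemma}

\begin{proof}
The first equality holds because $\cX$ is of finite type. By Proposition~\ref{p:higgs}, the right-hand side of \eqref{e:gr} vanishes for $p<0$. So an element $s\in F_{-1}$ lies in every $F_p$, and its extension to $\cX$ is divisible by every power of $\hbar$. By Krull's intersection theorem, this extension vanishes near $\cH_0$. Its support is thus closed, stable under rescaling and disjoint from $\cH_0$.

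Now let $(E,\nabla)\in\cM(a)$, and apply Theorem~\ref{t:FHZ}\,(2) to the family $(\hbar,E,\hbar\nabla)$ over $\C[[\hbar]]$. It shows that the closure of the orbit of $(E,\nabla)$ in $\cX$ meets $\cH_0$. Hence the support is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $u=X^\alpha v$, and let $p$ be its total weight. By Proposition~\ref{p:local}\,(3), the map $\hbar^pu(A/\hbar)$ is polynomial in $(\hbar,A)$. It is equivariant under changes of trivialization of $\hbar$-connections when $\hbar\neq0$, hence for all $\hbar$. Substituting it for $u(A)$ in \eqref{e:Phi}, we get an extension of $\hbar^p\Phi_a(\theta\otimes u)$ to $\cX$. Again by Proposition~\ref{p:local}\,(3), the restriction of this extension to $\cH_0$ is $\theta\cdot\xi^\alpha$.

Let $\theta_j$ be a basis of $H$. The sections $\theta_j\xi^\alpha$ form a homogeneous basis of $H^0(\cH_0,\Theta)$, by Proposition~\ref{p:higgs}. From \eqref{e:gr} and Lemma~\ref{l:filt} it follows that the sections $\Phi_a(\theta_j\otimes X^\alpha v)$ form a basis of $H^0(\cM(a),\Theta)$. The vectors $\theta_j\otimes X^\alpha v$ span $H\otimes\cC(a)$, by Lemma~\ref{l:span}. Both assertions follow.
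\end{proof}

\begin{Corollary}\label{c:dense}
Assume that $\cM(a)$ is reduced, and fix $0\ne\theta\in H$. On any finite dimensional subspace of $\cC(a)$, every conformal block agrees with a finite linear combination of blocks of connections with respect to $\theta$.
\end{Corollary}

\begin{proof}
Suppose that all blocks of connections vanish on $u\in\cC(a)$. Then the section $\Phi_a(\theta\otimes u)$ vanishes at all closed points, so it is zero. By Theorem~\ref{t:main} we get $u=0$.
\end{proof}

By Lemma~\ref{l:generic}, the corollary applies when all poles are generic and all connections in $\cM(a)$ are irreducible. This is the case if one of the generic poles is ramified.

\section{Recovery of a ramified connection from its conformal blocks}\label{s:ram}

In this section $G=\SL_r$, and $a$ is generic ramified at a point $x$ of multiplicity $m$. We use the notation of Example~\ref{x:ram}.

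\begin{Proposition}\label{p:onto}
The evaluation map $V_x(a)\to L$, $u\mapsto u(A_\nu)$, is surjective.
\end{Proposition}

\begin{proof}
Let $\rho$ be the half sum of the positive coroots. If $u\in L_j$ has $\rho$-eigenvalue $e$, we give $u$ the principal degree $rj+e$, and we give $z^k\otimes u\in\C((z))\otimes L$ the order $rk-e$. The operator $\res z^kY(u,z)dz$ then raises the principal degree by $r(j-1)$ minus the order of $z^k\otimes u$.

The matrix $J$ has order $1$, and $A_\nu=\kappa z^{-m}J+(\text{terms of higher order})$ with $\kappa\neq0$. Since $mr-1>r$, the order of $\partial^kA_\nu$ is at least $(k+1)(1-mr)$, and the inequality is strict for $k>0$. So the $L_j$-component of $\gamma_{A_\nu}W_i$ has order at least $(d_i-j)(1-mr)$. Its contribution to $W_{i,n}$ raises the principal degree by at most
\[
 r(j-1-n)+(d_i-j)(mr-1).
\]
This bound is strictly decreasing in $j$, and the contribution of $j=0$ is a scalar. Put $k=rn+(d_i-1)(1-mr)$. By Lemma~\ref{l:expand}, the operator $W_{i,n}$ at $A=A_\nu$ is the sum of a scalar, a nonzero multiple of $\widehat{J^k}$, and terms which raise the principal degree by less than $-k$.

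As $(i,n)$ varies, $k$ runs through all integers not divisible by $r$. By the principal realization of the basic representation \cite{KKLW}, the operators $\widehat{J^k}$ with $k<0$ and $r\nmid k$ generate $L$ from $\vac$. The proposition follows by induction on the principal degree.
\end{proof}

Put $O=\cO(C\setminus x)\subset\C((z))$. Inserting vacuum vectors at the other poles, we regard $H$ as the space of $\fg\otimes O$-invariant functionals on $L$.

\begin{Lemma}\label{l:stab}
Let $\mathfrak s$ be the set of $y\in\fg((z))$ for which there is a scalar $c(y)$ with $\theta\circ\hat y=c(y)\theta$ for all $\theta\in H$. Then $\mathfrak s=\fg\otimes O$.
\end{Lemma}

\begin{proof}
The set $\mathfrak s$ is a Lie subalgebra containing $\fg\otimes O$. As $\fg$ is simple, $\mathfrak s=\fg\otimes S$ for a subring $S\supset O$ of $\C((z))$. Applying $\theta$ to the commutator of $\hat y_1$ and $\hat y_2$, we get
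\[
 c([y_1,y_2])+\res(y_1',y_2)dz=0\qquad(y_1,y_2\in\mathfrak s).
\]
Taking $y_1$ constant, we see that $c$ vanishes on $[\fg,\mathfrak s]=\mathfrak s$. So the residue vanishes for all $y_1,y_2$. In particular $\res sf_1\,df_2=0$ for $s\in S$ and $f_1,f_2\in O$. Thus $S$ is orthogonal to all regular forms on $C\setminus x$, and Serre duality gives $S=O$.
\end{proof}

\begin{Theorem}\label{t:emb}\leavevmode
\begin{enumerate}
\item The sections of $\Theta$ on $\cM(a)$ have no common zero. They separate isomorphism classes of connections, and they separate tangent vectors.
\item Assume that $D=mx$, and let $\sigma\in G((z))$. The formal connection $d+A_\nu dz$ extends to a connection on $E_\sigma$ belonging to $\cM(a)$ if and only if, for every $\theta\in H$, the functional $u\mapsto\theta(\hat\sigma u(A_\nu))$ on $V(a)$ is a conformal block.
\end{enumerate}
\end{Theorem}

\begin{proof}
(1) Take a point of $\cM(a)$ over $\C$ or $\C[\epsilon]/(\epsilon^2)$. Trivialize the bundle on $C\setminus x$, and choose the formal trivialization of Lemma~\ref{l:generic}\,(1) at $x$. The transition element $\sigma$ determines both the bundle and the connection. By Proposition~\ref{p:onto}, the values of the sections of $\Theta$ at this point determine the functionals $\theta\circ\hat\sigma$ on $L$, up to a scalar independent of $\theta$. These functionals are nonzero for $\theta\neq0$, so there is no common zero.

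Consider a tangent vector $(1+\epsilon y)\sigma$ whose image in projective space is zero. Then $y\in\mathfrak s$. By Lemma~\ref{l:stab}, the factor $1+\epsilon y$ is a change of the outer trivialization. So the tangent vector is zero.

Suppose next that $\sigma_1$ and $\sigma_2$ have the same image, and put $\sigma=\sigma_2\sigma_1^{-1}$. Then $\theta\circ\hat\sigma=c\,\theta$ for all $\theta$, with $c\ne0$. Hence $\sigma$ normalizes $\mathfrak s=\mathfrak{sl}_r(O)$, and also the algebra $M_r(O)$ which it generates. It follows that $\sigma^{-1}O^r=I^{\oplus r}$ for an invertible $O$-module $I\subset\C((z))$. So $E_\sigma=\eta^{\oplus r}$, where $\eta$ is the line bundle of degree zero glued from $I$ and $\C[[z]]$.

For a line bundle $F$ of degree $g-1$, there is $\theta_F\in H$ which vanishes exactly at the bundles $E$ with $H^0(E\otimes F)\ne0$. If $\eta$ were nontrivial, we could choose $F$ with $H^0(F)=0$ and $H^0(F\otimes\eta)\neq0$, since no translation preserves the theta divisor of the Jacobian. This contradicts $\theta_F(\hat\sigma\vac)=c\,\theta_F(\vac)$. Hence $I=Of$ with $f\in\C[[z]]^\times$. Taking determinants gives $f^r\in O^\times=\C^\times$. Thus $\sigma\in\SL_r(O)$, and the two connections are isomorphic.

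(2) The condition is necessary by Proposition~\ref{p:ward}. Assume that it holds. For every vector field $f\partial_z$ on $C^\circ$, some section of $\cW_C\otimes K$ has the expansion $f\omega+f_0\vac$. By Proposition~\ref{p:onto} and \eqref{e:cov}, the operator $T^{A_\nu^\sigma}(f)$ acts on all $\theta\in H$ by one scalar. The same is true of $T(f)$, by the invariance of $\theta$ used in Proposition~\ref{p:ward}. Subtracting and using \eqref{e:vir}, we get $fA_\nu^\sigma\in\mathfrak s=\fg\otimes O$. So $A_\nu^\sigma dz$ is regular on $C^\circ$. The resulting connection is irreducible, hence it belongs to $\cM(a)$.
\end{proof}

\section{Linearization of generalized isomonodromic deformation}\label{s:iso}

We return to a general $G$. Let $(C_t,D_t)$ be a holomorphic family over a disk, with a relative coordinate $z$ at each pole. We use the characterization of the deformation by integrability, as in \cite{JMU} and \cite[Sections~9--11]{I}.

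\begin{Definition}
A family of semistable connections $(E_t,\nabla_t)$ is a \emph{generalized isomonodromic deformation} if it extends to an integrable connection on the total space of the $C_t^\circ$, which near each pole has the form $d+A\,dz+B\,dt$ with $z^{m}A$ and $z^{m-1}B$ holomorphic.
\end{Definition}

The integrability condition near a pole is
\begin{equation}\label{e:flat}
 \partial_tA=\partial_zB+[A,B].
\end{equation}
Call a pair $(i,n)$ a \emph{time index} if $m(d_i-2)<n<m(d_i-1)$. For such a pair put $q_{i,n}(A)=z^np_i^\sharp(A)$. This element commutes with $A$, and it has a pole of order at most $m-1$.

\begin{Lemma}\label{l:times}
Assume that the leading coefficient of $A$ is regular. Then there are unique functions $b_{i,n}(t)$, indexed by the time indices, such that $B\equiv\sum b_{i,n}q_{i,n}(A)$ modulo $\fg[[z]]$. If the pole is generic, these functions depend only on the polar invariants and their derivatives in $t$.
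\end{Lemma}

\begin{proof}
Put $X=z^mA$. By \eqref{e:flat}, the element $z^{m-1}B$ commutes with $X$ modulo $z^{m-1}$. By Kostant's theorem, $\ad X$ has constant rank on the regular locus, and the $p_i^\sharp(X)$ form a basis of its kernel. This proves the first assertion.

For $k\geq m(d_j-1)$, the equation \eqref{e:flat} gives
\[
 \frac d{dt}\res z^kp_j(A)dz=\sum b_{i,n}\res\big(z^kp_j^\sharp(A),\partial_zq_{i,n}(A)\big)dz .
\]
The left-hand side is the derivative of a polar invariant. The residues on the right do not change when we add a holomorphic term to $A$ or conjugate $A$ by $G[[z]]$. So they depend only on the polar invariants. We must show that this linear system has a unique solution.

Let $\mathfrak z$ be the $\C[[z]]$-span of the $p_j^\sharp(X)$. We need to see that an element $q\in\mathfrak z[z^{-1}]$ with $\res(\eta,dq)=0$ for all $\eta\in\mathfrak z$ lies in $\mathfrak z$. If $X(0)$ is regular semisimple, we conjugate $\mathfrak z$ to the power series with values in a Cartan subalgebra, and the claim is clear. In the ramified case, $\mathfrak z$ is the traceless part of $\C[[z]][X]\cong\C[[w]]$, and the pairing is $\res_{w=0}\eta\,dq$. It also vanishes for $\eta\in\C[[z]]$, since $q$ is traceless. So $dq$ has no pole in $w$, and $q\in\mathfrak z$.
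\end{proof}

We next describe the irregular times on the side of the $W$-algebra. For a time index, define an operator on $R_m\otimes L$ by
\[
 (\delta_{i,n}u)(A)=du_A\big(\partial_zq_{i,n}(A)\big)+\widehat{q_{i,n}(A)}\,u(A).
\]

\begin{Proposition}\label{p:endo}
For each time index, there is a unique $\cW$-endomorphism $\partial_{i,n}$ of $\bV_m$ with $\partial_{i,n}v=W_{i,n}v$. It is given by
\[
 \partial_{i,n}=\res z^nc_i(A)dz-\delta_{i,n}.
\]
\end{Proposition}

\begin{proof}
Uniqueness is clear. The operator $\delta_{i,n}$ commutes with $\cW$ by the second formula of \eqref{e:cov}, and so does multiplication by a function. It remains to evaluate on $v$.

For $j\geq2$, the $L_j$-component of $\gamma_AW_i$ has a pole of order at most $m(d_i-2)$. The monomials with derivatives in the $L_1$-component have poles of order at most $m(d_i-2)+1$. Since $n>m(d_i-2)$, none of these terms contributes to $W_{i,n}v$. By Lemma~\ref{l:expand},
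\[
 (W_{i,n}v)(A)=\res z^nc_i(A)dz\cdot\vac-\widehat{q_{i,n}(A)}\vac ,
\]
which is the required equality.
\end{proof}

Lift $\partial_t$ to a vector field on the total space of the $C_t^\circ$ which is meromorphic along the poles. Near $x$ it has the form $\partial_t+f_x(z,t)\partial_z$. We write $T(f)=\sum_xT(f_x)$, both on $\bL$ and on the $\cW$-module $\bV$; on $\bV$ it acts through the operators $T^A(f_x)$. The spaces $H$ of the curves $C_t$ carry the projective connection of \cite{TUY}. A family $\theta_t$ is horizontal for it if $\partial_t\theta_t+\theta_t\circ T(f)$ is a multiple of $\theta_t$.

\begin{Theorem}\label{t:lin}
Let $(E_t,\nabla_t)$ be a generalized isomonodromic deformation with regular leading coefficients, and let $\theta_t\neq0$ be a horizontal family. For a suitable trivialization of $\Theta$ along the family, the conformal blocks $\psi_t(u)=\Phi(\theta_t\otimes u)(E_t,\nabla_t)$ satisfy
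\begin{equation}\label{e:linear}
 \frac d{dt}\psi_t(u)=-\psi_t\Big(T(f)u+\sum_{x,i,n}b_{x,i,n}\,\partial_{x,i,n}u\Big)
 \qquad\text{for all }u\in\bV .
\end{equation}
If all poles are generic, the coefficients $f$ and $b$ do not depend on the connection.
\end{Theorem}

\begin{proof}
We compute to first order at a given $t$. Extend the outer trivialization by parallel transport along the lifted vector field. Then the transition element satisfies $(\partial_t+f\partial_z)\sigma=\sigma(B+fA)$. Since $[T(f),\hat y]=-\widehat{fy'}$, we have, up to a scalar,
\[
 \hat\sigma_{t+\epsilon}=\big(1+\epsilon T(f)\big)\,\hat\sigma_t\,
 \big(1-\epsilon T(f)+\epsilon\widehat{fA}+\epsilon\hat B\big).
\]
When we apply $\theta_{t+\epsilon}$, the first factor cancels by horizontality. Using \eqref{e:vir}, we obtain
\[
 \frac d{dt}(\theta_t\circ\hat\sigma_t)=\theta_t\circ\hat\sigma_t\circ\big(-T^A(f)+\hat B+c(t)\big)
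\]
for a holomorphic scalar function $c(t)$.

The derivative of $u(A)$ is $du_A(\partial_zB+[A,B])$, by \eqref{e:flat}. Hence $d\psi_t(u)/dt$ is the value of $\theta_t\circ\hat\sigma_t$ on the vector
\[
 -T^A(f)u(A)+\Big(\hat Bu(A)+du_A\big(\partial_zB+[A,B]\big)\Big)+c(t)u(A).
\]
The expression in the large parentheses is linear in $B$. It vanishes for $B\in\fg[[z]]$, by Proposition~\ref{p:local}\,(1). So by Lemma~\ref{l:times} it equals $\sum b_{x,i,n}(\delta_{x,i,n}u)(A)$. Proposition~\ref{p:endo} now gives \eqref{e:linear}, up to a term $\tilde c(t)\psi_t(u)$ with $\tilde c$ independent of $u$. We remove this term by rescaling the trivialization of $\Theta$. The last assertion follows from Lemma~\ref{l:times}.
\end{proof}

The function $\tau(t)=\psi_t(v)$ is holomorphic, and it vanishes exactly where $\theta_t(E_t)=0$.

\begin{Example}
Let $C=\mathbb P^1$, with projective coordinates $z$, and let $E_t$ be trivial. In a global trivialization, the one point functions of the currents and of $\omega$ vanish. By \eqref{e:vir} we get $\psi(T(f)v)=\tau\sum_x\frac12\res f_x(A,A)dz$. For the motion of a logarithmic pole $x$ we have $f_x=-1$, and the other $f_y$ are zero. Then \eqref{e:linear} gives
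\[
 \frac{d}{dt}\log\tau=\tfrac12\res_x(A,A)dz,
\]
which is the definition of the tau function in \cite{JMU}.
\end{Example}

\begin{Example}
Let $G=\SL_2$, $C=\mathbb P^1$ and $D=4\infty$, with a generic ramified pole. Then $\cM(a)$ is the space of initial conditions of the first Painlev\'e equation. Its time corresponds to $f=0$ and the time index $(1,3)$. We have $N=1$ and we may take $X_1=W_{1,3}$, so that $X_1^kv=\partial_{1,3}^kv$. Normalize the time by $b_{1,3}=-1$. Then \eqref{e:linear} gives $\psi_t(X_1^kv)=\tau^{(k)}(t)$. By Theorem~\ref{t:main}, the quotients $\tau^{(k)}/\tau$ with $k\geq0$ form a basis of the rational functions on $\cM(a)$ whose only singularity is at most a simple pole along $\tau=0$. By Theorem~\ref{t:emb}, the sequence $[\tau:\tau':\tau'':\cdots]$ separates all points and tangent vectors of $\cM(a)$, including those at the movable poles.
\end{Example}

\begin{thebibliography}{99}
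\small

\bibitem{AHLH} Alper J., Halpern-Leistner D., Heinloth J., Existence of moduli spaces for algebraic stacks, \emph{Invent. Math.} \textbf{234} (2023).

\bibitem{ACL} Arakawa T., Creutzig T., Linshaw A.R., $W$-algebras as coset vertex algebras, \emph{Invent. Math.} \textbf{218} (2019).

\bibitem{BM} Bakalov B., Milanov T., $\mathcal W$-constraints for the total descendant potential of a simple singularity, \emph{Compos. Math.} \textbf{149} (2013).

\bibitem{BL} Beauville A., Laszlo Y., Conformal blocks and generalized theta functions, \emph{Comm. Math. Phys.} \textbf{164} (1994).

\bibitem{BNR} Beauville A., Narasimhan M.S., Ramanan S., Spectral curves and the generalised theta divisor, \emph{J. Reine Angew. Math.} \textbf{398} (1989).

\bibitem{BE} Belliard R., Eynard B., From the quantum geometry of Fuchsian systems to conformal blocks of $W$-algebras, arXiv:1907.10543.

\bibitem{BZF} Ben-Zvi D., Frenkel E., Geometric realization of the Segal--Sugawara construction, in \emph{Topology, Geometry and Quantum Field Theory}, Cambridge University Press, 2004.

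\bibitem{BZN} Ben-Zvi D., Nevins T., $\mathcal W$-symmetry of the ad\`elic Grassmannian, \emph{Comm. Math. Phys.} \textbf{293} (2010).

\bibitem{BS} Bouwknegt P., Schoutens K., $\mathcal W$ symmetry in conformal field theory, \emph{Phys. Rep.} \textbf{223} (1993).

\bibitem{BrS} Bremer C.L., Sage D.S., Isomonodromic deformations of connections with singularities of parahoric formal type, \emph{Comm. Math. Phys.} \textbf{313} (2012).

\bibitem{DG} Donagi R., Gaitsgory D., The gerbe of Higgs bundles, \emph{Transform. Groups} \textbf{7} (2002).

\bibitem{DP} Donagi R., Pantev T., Langlands duality for Hitchin systems, \emph{Invent. Math.} \textbf{189} (2012).

\bibitem{Fa1} Faltings G., A proof for the Verlinde formula, \emph{J. Algebraic Geom.} \textbf{3} (1994).

\bibitem{Fa2} Faltings G., Theta functions on moduli spaces of $G$-bundles, \emph{J. Algebraic Geom.} \textbf{18} (2009).

\bibitem{FF} Feigin B., Frenkel E., Integrals of motion and quantum groups, in \emph{Lecture Notes in Math.}, Vol.~1620, Springer, 1996.

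\bibitem{FHZ} Fernandez Herrero A., Zhang S., Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic, arXiv:2307.16755.

\bibitem{FBZ} Frenkel E., Ben-Zvi D., \emph{Vertex algebras and algebraic curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem{FG} Frenkel E., Gaiotto D., Quantum Langlands dualities of boundary conditions, $D$-modules, and conformal blocks, \emph{Commun. Number Theory Phys.} \textbf{14} (2020).

\bibitem{FKRW} Frenkel E., Kac V., Radul A., Wang W., $\mathcal W_{1+\infty}$ and $\mathcal W(gl_N)$ with central charge $N$, \emph{Comm. Math. Phys.} \textbf{170} (1995).

\bibitem{Fr} Frenkel I.B., Representations of Kac--Moody algebras and dual resonance models, in \emph{Lectures in Appl. Math.}, Vol.~21, Amer. Math. Soc., 1985.

\bibitem{FKN} Fukuma M., Kawai H., Nakayama R., Infinite dimensional Grassmannian structure of two-dimensional quantum gravity, \emph{Comm. Math. Phys.} \textbf{143} (1992).

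\bibitem{GT} Gaiotto D., Teschner J., Irregular singularities in Liouville theory and Argyres--Douglas type gauge theories, \emph{J. High Energy Phys.} (2012), no.~12, 050.

\bibitem{GIL} Gamayun O., Iorgov N., Lisovyy O., Conformal field theory of Painlev\'e VI, \emph{J. High Energy Phys.} (2012), no.~10, 038.

\bibitem{Ga} Gavrylenko P., Isomonodromic $\tau$-functions and $W_N$ conformal blocks, arXiv:1505.00259.

\bibitem{GM} Gavrylenko P., Marshakov A., Free fermions, $W$-algebras and isomonodromic deformations, arXiv:1605.04554.

\bibitem{Gi} Ginzburg V., The global nilpotent variety is Lagrangian, \emph{Duke Math. J.} \textbf{109} (2001).

\bibitem{HL} Halpern-Leistner D., The equivariant Verlinde formula on the moduli of Higgs bundles, with an appendix by C.~Teleman, arXiv:1608.01754.

\bibitem{HN} Hao Q., Neitzke A., A new construction of $c=1$ Virasoro blocks, arXiv:2407.04483.

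\bibitem{I} Inaba M., Moduli space of factorized ramified connections and generalized isomonodromic deformation, \emph{SIGMA} \textbf{19} (2023), 013, arXiv:2108.09667.

\bibitem{IIS} Inaba M., Iwasaki K., Saito M.-H., Moduli of stable parabolic connections, Riemann--Hilbert correspondence and geometry of Painlev\'e equation of type VI.~I, \emph{Publ. Res. Inst. Math. Sci.} \textbf{42} (2006).

\bibitem{IK} Inaba M., Komyo A., Moduli space of irregular singular $\lambda$-connections and the relative symplectic form, arXiv:2610.40352.

\bibitem{IS} Inaba M., Saito M.-H., Moduli of unramified irregular singular parabolic connections on a smooth projective curve, \emph{Kyoto J. Math.} \textbf{53} (2013).

\bibitem{ILT} Iorgov N., Lisovyy O., Teschner J., Isomonodromic tau-functions from Liouville conformal blocks, \emph{Comm. Math. Phys.} \textbf{336} (2015).

\bibitem{JMU} Jimbo M., Miwa T., Ueno K., Monodromy preserving deformation of linear ordinary differential equations with rational coefficients.~I, \emph{Phys.~D} \textbf{2} (1981).

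\bibitem{KKLW} Kac V.G., Kazhdan D.A., Lepowsky J., Wilson R.L., Realization of the basic representations of the Euclidean Lie algebras, \emph{Adv. Math.} \textbf{42} (1981).

\bibitem{KS} Kac V., Schwarz A., Geometric interpretation of the partition function of 2D gravity, \emph{Phys. Lett.~B} \textbf{257} (1991).

\bibitem{KNR} Kumar S., Narasimhan M.S., Ramanathan A., Infinite Grassmannians and moduli spaces of $G$-bundles, \emph{Math. Ann.} \textbf{300} (1994).

\bibitem{LS} Laszlo Y., Sorger C., The line bundles on the moduli of parabolic $G$-bundles over curves and their sections, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{30} (1997).

\bibitem{Mo} Moore G., Geometry of the string equations, \emph{Comm. Math. Phys.} \textbf{133} (1990).

\bibitem{Na} Nagoya H., Irregular conformal blocks, with an application to the fifth and fourth Painlev\'e equations, \emph{J. Math. Phys.} \textbf{56} (2015).

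\bibitem{NN} Nagoya H., Nakagawa H., Degeneration limits of Virasoro vertex operators and Painlev\'e tau functions, arXiv:2601.11111.

\bibitem{Ngo} Ng\^o B.C., Le lemme fondamental pour les alg\`ebres de Lie, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{111} (2010).

\bibitem{RT} Ra\"is M., Tauvel P., Indice et polyn\^omes invariants pour certaines alg\`ebres de Lie, \emph{J. Reine Angew. Math.} \textbf{425} (1992).

\bibitem{SMJ} Sato M., Miwa T., Jimbo M., Holonomic quantum fields.~II, \emph{Publ. Res. Inst. Math. Sci.} \textbf{15} (1979).

\bibitem{Si} Simpson C., The Hodge filtration on nonabelian cohomology, in \emph{Proc. Sympos. Pure Math.}, Vol.~62, Part~2, Amer. Math. Soc., 1997.

\bibitem{TUY} Tsuchiya A., Ueno K., Yamada Y., Conformal field theory on universal family of stable curves with gauge symmetries, \emph{Adv. Stud. Pure Math.} \textbf{19} (1989).

\end{thebibliography}

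\end{document}
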